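\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\JJ}{\mathcal J}
\newcommand{\GG}{\mathcal G}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\pl}{\mathrm{pl}}
\newcommand{\s}{\sigma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Low temperature order for Ising models\\ with non-summable pair interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove long range order at low temperature for Ising models on $\Z^d$, $d\ge2$, whose pair interaction has no definite sign and need not be absolutely summable. Besides the Peierls condition, we assume only Fourier and $\ell^2$ bounds on the dyadic pieces of the interaction. As examples, we show that ferromagnetism survives an oscillating tail $\cos(k_*r)/r^p$ for every $p>(d+1)/2$, an exponent that cannot be lowered, and that the three-dimensional RKKY model is ferromagnetic at small Fermi momentum.
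\end{abstract}

\section{Introduction}

Contour methods describe a low temperature phase as a dilute gas of defects of a ground state. If the spins interact at all distances, so do the defects, and one must show that these forces do not spoil the Peierls estimate.

Ginibre, Grossmann and Ruelle \cite{GGR} did this for perturbations of the Ising model with a small first moment $\sum_x|x||J(x)|$; see \cite{Us} for many-body perturbations. Park \cite{Pa} extended the Pirogov--Sinai theory to fast polynomial decay. Procacci \cite{Pr} gave a convergence criterion for abstract polymers with a stable pair potential of either sign. He applied it to the disordered phase of the BEG model with couplings $r^{-d-\lambda}$, for any $\lambda>0$.

More recently, the multiscale contours of Fr\"ohlich and Spencer \cite{FS2} were adapted to all summable ferromagnetic power laws in $d\ge2$ \cite{ABEH}. This led to a convergent cluster expansion \cite{ABMRW}, and to a phase transition for competing power laws with a dominant ferromagnetic tail \cite{EWZZ}.

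All these works estimate the interaction between defects by its absolute value, and some restriction is certainly needed: an arbitrarily weak antiferromagnetic tail $r^{-s}$ with $d<s\le d+1$ destroys the magnetization \cite{vE,BCK}. However, the long range forces in a metal oscillate. The RKKY coupling between localized moments \cite{RK} and the Friedel interaction in an alloy behave like $\cos(2k_Fr)/r^d$, which is not absolutely summable. The proofs of order for non-summable forces that we know of use reflection positivity and concern dipoles \cite{FS1,Gi}. For the RKKY interaction there are theorems of Mermin--Wagner type \cite{Br}, but to our knowledge there is no proof of a phase transition.

In this paper we prove a Peierls theorem without absolute summability, reflection positivity or correlation inequalities. It applies to oscillating tails $r^{-p}$ for all $p>(d+1)/2$, which is the threshold of thermodynamic stability. The main difficulty is that the small defects might form a density wave in resonance with the interaction. Such a wave, however weak, would act coherently on large contours, so it must be excluded at all scales.

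We do this with two copies of the system. Given the positions of their defects, the choice of which copy carries which defect is a polymer system with a sign on each polymer and no external field. We bound its fluctuations in operator norm, one scale at a time. This bound takes the place of the absolute convergence criterion of \cite{Pr}. It shows that a Peierls estimate implies a strictly better one, and a continuity argument concludes.

Several ingredients are borrowed. Duplicated variables and the exchange of disagreement clusters are classical \cite{Le,vdB}, and they were recently used for covariance bounds in \cite{MS,PS}. Operator norm conditions at high temperature go back to \cite{BB}, and the covariance flow \eqref{flow} is the trickle-down equation of \cite{AKV}. Our grouping of contours follows \cite{FS2,ABEH}. The Gaussian linearization of quadratic forms is the one used for the Hanson--Wright inequality \cite{RV}.

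Section 2 defines the model and states the results. Section 3 proves theorem 1: the polymer estimate is in subsection 3.1, the contours and the two copies in 3.2 and 3.3, the improvement of the Peierls estimate in 3.4 and 3.5, and the conclusion in 3.6. Section 4 treats the oscillating examples.

\section{Non-summable interactions: notations and results}

\subsection{The model}

Let $d\ge2$ and $R_k=2^k$. We write $|x|$ for the $\ell^1$ norm and use it for all distances. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector or the operator norm of a matrix, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. For a set $A$ of sites, $\partial A$ is the set of nearest neighbour bonds leaving $A$.

An interaction is a series $J=\sum_{k\ge0}J_k$ of even real functions on $\Z^d$, where $J_k(x)=0$ unless $0<|x|\le R_k$. Put $\hat J_k(q)=\sum_xJ_k(x)e^{iq\cdot x}$. We assume that there are $\delta\in(0,1)$ and $C_0$ such that, for all $k$ and $q\in[-\pi,\pi]^d$,
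\begin{gather}
|\hat J_k(q)|\le C_0R_k^{-\delta},\tag{H1}\\
\sum_xJ_k(x)^2\le C_0^2R_k^{-1-2\delta},\tag{H2}\\
|\hat J_k(q)-\hat J_k(0)|\le C_0R_k^{-\delta}|q|^{1+\delta}.\tag{H3}
\end{gather}
Condition (H1) gives stability, (H2) is slightly stronger than $\sum_x|x|J(x)^2<\infty$, and (H3) asks for regularity at the ordering wave vector only. We also assume the Peierls condition: for some $c_0>0$,
\begin{equation}
\sum_k\sum_{x\in A,\,y\notin A}J_k(x-y)\ge c_0|\partial A|\qquad\text{for all finite }A\subset\Z^d.\tag{P}
\end{equation}
By Plancherel's identity, (P) holds whenever $\hat J=\sum_k\hat J_k$ satisfies
\begin{equation}\label{LT}
\hat J(0)-\hat J(q)\ge c|q|^2\qquad\text{on }[-\pi,\pi]^d
\end{equation}
with $c>0$. This is a nondegenerate form of the Luttinger--Tisza ground state criterion \cite{LT}.

On the torus $\Lambda=(\Z/L\Z)^d$ we keep the terms with $R_k<L/2$ and regard them as convolution matrices. For $\s\in\{-1,1\}^\Lambda$ set
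\[
H(\s)=-\frac12\sum_{R_k<L/2}\ip{\s}{J_k\s},\qquad \mu_L(\s)\propto e^{-\beta H(\s)}.
\]
By (H1), dropping the terms beyond $R_k$ changes the energy per site by $O(R_k^{-\delta})$. Hence the pressure
\[
P(\beta,h)=\lim_{L\to\infty}L^{-d}\log\sum_\s e^{-\beta H(\s)+\beta h\sum_x\s_x}
\]
exists. Again by (H1), the local field $h_x=\sum_k(J_k\s)_x$ converges in $L^2$ under any translation invariant measure on $\{-1,1\}^{\Z^d}$. We call such a measure a Gibbs state if the conditional mean of each $\s_x$, given the other spins, is $\tanh\beta h_x$.

\subsection{Results}

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)} and {\rm(P)}. There are $\beta_0,c,C>0$ such that, for $\beta\ge\beta_0$ and $L\ge L_0(\beta)$, there is a translation invariant probability measure $\mu_L^+$, with spin reversed image $\mu_L^-$, having the following properties.
\begin{enumerate}
\item[\rm(i)] The total variation distance between $\mu_L$ and $\frac12(\mu_L^++\mu_L^-)$ tends to zero as $L\to\infty$.
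\item[\rm(ii)] $\mu_L^+(\s_0)\ge1-e^{-c\beta}$.
\item[\rm(iii)] The truncated two-point function $u(x)=\mu_L^+(\s_0\s_x)-\mu_L^+(\s_0)^2$ satisfies
\[
0\le\hat u\le\beta^C,\qquad \sum_{|x|\le R}|x|\,u(x)^2\le(\log R)^C\quad(R\ge3).
\]
\end{enumerate}
Consequently $\liminf_L\min_{x,y}\mu_L(\s_x\s_y)\ge1-2e^{-c\beta}$, and
\[
P(\beta,h)\ge P(\beta,0)+(1-e^{-c\beta})\beta|h|.
\]
The weak limit points of $\mu_L^+$ and $\mu_L^-$ are Gibbs states with magnetizations of opposite sign.
\end{theorem}

In the next two statements $J$ is decomposed by the smooth dyadic partition described in section 4.

\begin{corollary}\label{osc}
Let $\varphi\in\mathbb R$, let $k_*>0$ not be the Euclidean length of a vector of $2\pi\Z^d$, and let
\[
J(x)=\one_{\{|x|=1\}}+\varepsilon\,\frac{\cos(k_*\|x\|+\varphi)}{\|x\|^p},\qquad x\ne0.
\]
If $p>(d+1)/2$, theorem \ref{main} applies for all sufficiently small $|\varepsilon|$. If $p<(d+1)/2$ and $\varepsilon\ne0$, then $L^{-d}\min H$ is unbounded below for at least one of the couplings $\pm\varepsilon$.
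\end{corollary}

\begin{corollary}\label{rkky}
Let $d=3$ and $F(z)=(\sin z-z\cos z)/z^4$. For all sufficiently small $k_F>0$, theorem \ref{main} applies to the RKKY interaction $J(x)=F(2k_F\|x\|)$, $x\neq0$.
\end{corollary}

\noindent{\bf Remark.} No part of $J$ has to be small in theorem \ref{main}, and corollary \ref{rkky} involves no added nearest neighbour term. The first moment condition of \cite{GGR} covers the tail in corollary \ref{osc} only for $p>d+1$. Multiplying $\s_x$ by $e^{iq_0\cdot x}$, with $q_0\in\{0,\pi\}^d$, gives the corresponding results for antiferromagnetic order. We do not treat phases unrelated by symmetry, nor interactions with discontinuous $\hat J$, and we do not classify all Gibbs states.

\section{Proof of theorem 1}

The constants $C,c$ depend only on $d,\delta,C_0,c_0$. We take $\beta$ large, and then $L\ge L_0(\beta)$. Let $n_0$ be the least power of two with $n_0\ge\beta$, and set
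\begin{gather*}
\nu=\max(50,2d),\qquad a=\lceil40\nu/\delta\rceil,\qquad n_j=n_0^{16^j},\qquad \rho_j=n_j^a,\\
r=\rho_0,\qquad \kappa=\sqrt\beta,\qquad \tau=c_0\beta/2.
\end{gather*}
Thus $\log r\ll\kappa\ll\tau$.

\subsection{A covariance bound for signed polymers}

A polymer is a nonempty set $V_i\subset\Lambda$, together with a level $j\ge0$ and a vector $v_i$ supported in $V_i$ with entries in $[-1,1]$. Consider a family of disjoint polymers such that, at each level $j$,
\begin{equation}\label{sparse}
|V_i|\le n_j^2,\qquad \diam V_i\le\rho_j^3,\qquad \dist(V_i,V_{i'})>\rho_j^2\quad(i\ne i').
\end{equation}
Let $D_j$ be the union of the polymers of level $j$, and put
\begin{equation}\label{W}
W_x=\sum_{j\ge0}n_j^3\,e^{-\dist(x,D_j)/\rho_j},
\end{equation}
where empty levels contribute zero. Let $\JJ=\sum_{R_k>r}\JJ_k$ be a finite sum of symmetric matrices, where $\JJ_k$ has range at most $R_k$ and $\|\JJ_k\|\le R_k^{-\delta/2}$. Give each polymer a sign $\zeta_i=\pm1$, and for $f\in\mathbb R^\Lambda$ define
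\[
t=\sum_i\zeta_iv_i,\qquad \pi_f(\zeta)\propto e^{\frac12\ip{t}{\JJ t}+\ip ft}.
\]

\begin{proposition}\label{poly}
For all $f,h\in\mathbb R^\Lambda$ we have $\mathrm{Var}_{\pi_f}\ip ht\le\sum_xW_xh_x^2$. In particular
\begin{equation}\label{subg}
\pi_0\big(e^{\ip ht}\big)\le\exp\Big(\frac12\sum_xW_xh_x^2\Big).
\end{equation}
The same bounds, with the same $W$, hold for any subfamily of the polymers.
\end{proposition}

\begin{proof}
Define $\|M\|_\rho=\sup_\phi\|e^\phi Me^{-\phi}\|$, where $\phi:\Lambda\to\mathbb R$ ranges over the functions with Lipschitz constant at most $1/\rho$. This norm is submultiplicative and decreases with $\rho$. If $M$ has range at most $\rho$, then $\|M\|_\rho\le C\|M\|$, as one sees by cutting $\Lambda$ into boxes of side comparable to $\rho$.

Keep only the polymers of level at most $j$. Let $\Sigma_j(f)$ be the covariance matrix of $t$ when only the ranges $R_k\le\rho_j$ are present, and $\Sigma_j'(f)$ the one with the ranges $R_k\le\rho_{j+1}$. Set $\Sigma_{-1}'=0$. For fixed $h$ let $q_j=\sup_f\ip h{\Sigma_j(f)h}$, and define $q_j'$ likewise. We prove by induction that
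\begin{align}
\sup_f\|\Sigma_j\|_{\rho_{j+1}}&\le n_j^3,& q_j&\le q_{j-1}'+Cn_j^{5/2}\sum_xh_x^2e^{-\dist(x,D_j)/\rho_j},\label{indA}\\
\sup_f\|\Sigma_j'\|_{\rho_{j+1}}&\le2n_j^3,& q_j'&\le e^{C/n_j}q_j.\label{indB}
\end{align}
For large $j$ the whole system is included, so this gives the variance bound. Then \eqref{subg} follows by integrating twice along $f=\theta h$, since $\pi_0(t)=0$. Passing to a subfamily only decreases $W$.

\smallskip
\emph{Adding ranges: \eqref{indA} implies \eqref{indB}.}
Let $K$ be the sum of the $\JJ_k$ with $\rho_j<R_k\le\rho_{j+1}$, plus its norm times the identity. The added term is immaterial because $\|t\|$ is constant. Then $K$ is positive semidefinite and
\[
\|K\|_{\rho_{j+1}}\le C\rho_j^{-\delta/2}\le Cn_j^{-4}.
\]
Add $\theta K$ to the interaction, with $0\le\theta\le1$, and let $\Phi(\theta,f)$ be the logarithm of the partition function. It satisfies
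\[
2\partial_\theta\Phi=\mathrm{Tr}(K\nabla^2\Phi)+\ip{\nabla\Phi}{K\nabla\Phi}.
\]
Therefore $\Sigma=\nabla^2\Phi$ solves
\begin{equation}\label{flow}
\partial_\theta\Sigma=\mathcal L\Sigma+\Sigma K\Sigma,\qquad \mathcal L=\tfrac12\mathrm{Tr}(K\nabla^2)+\ip{K\nabla\Phi}{\nabla}.
\end{equation}
The operator $\mathcal L$ generates a diffusion with bounded Lipschitz drift. Running this diffusion from $f_0=f$, with the drift at time $z$ evaluated at $\theta-z$, It\^o's formula gives
\[
\Sigma(\theta,f)=\E\,\Sigma(0,f_\theta)+\int_0^\theta\E\,(\Sigma K\Sigma)(\theta-z,f_z)\,dz.
\]
So $y(\theta)=\sup_f\|\Sigma(\theta,f)\|_{\rho_{j+1}}$ obeys $y(\theta)\le n_j^3+Cn_j^{-4}\int_0^\theta y^2$, whence $y\le2n_j^3$. Also
\[
\ip h{\Sigma K\Sigma h}\le\|K\|\,\|\Sigma\|\,\ip h{\Sigma h}\le Cn_j^{-1}\ip h{\Sigma h},
\]
and Gr\"onwall's lemma gives the bound on $q_j'$.

\smallskip
\emph{Adding a level: \eqref{indB} at $j-1$ implies \eqref{indA} at $j$.}
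Write $n=n_j$, $\rho=\rho_j$ and $\JJ'=\sum_{r<R_k\le\rho}\JJ_k$, so that $\|\JJ'\|\le1$. The indices $i,i'$ now run over level $j$, and $\bar t=\sum_i\zeta_iv_i$. Let $\Phi$ be the logarithm of the partition function of the lower levels with interaction $\JJ'$. Its Hessian $\Sigma'=\Sigma_{j-1}'$ satisfies $\|\Sigma'\|_\rho\le n^{1/4}$ at every field.

Distinct polymers of level $j$ do not interact directly. Hence the marginal law of their signs is proportional to
\[
\exp\big(\ip f{\bar t}+\Phi(f+\JJ'\bar t)\big).
\]
The vector $\JJ'v_i$ has norm at most $n$ and is supported within distance $\rho$ of $V_i$. Taking $\phi=\dist(\cdot,V_i)/\rho$, we obtain
\begin{equation}\label{resp}
|\ip h{\Sigma'\JJ'v_i}|\le e\,n^{5/4}\alpha_i(h),\qquad \alpha_i(h)=\big\|he^{-\dist(\cdot,V_i)/\rho}\big\|.
\end{equation}
Put $d_{ii'}=\dist(V_i,V_{i'})$. By \eqref{resp} with $h=\JJ'v_{i'}$, changing $\zeta_{i'}$ changes the conditional law of $\zeta_i$ by at most
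\[
\mathsf D_{ii'}=Cn^3e^{-d_{ii'}/\rho}\qquad(i\neq i')
\]
in total variation. Set $\mathsf D_{ii}=0$. By \eqref{sparse},
\begin{equation}\label{dob}
\sum_{i'}\mathsf D_{ii'}e^{d_{ii'}/2\rho}\le Cn^5\sum_{|z|>\rho^2}e^{-|z|/2\rho}\le\frac1{20},
\qquad \sum_ie^{-\dist(x,V_i)/\rho}\le2 .
\end{equation}

We use F\"ollmer's estimate \cite{Fo}. If the matrix $\mathsf D$ bounds the Dobrushin coefficients and has row sums at most some constant less than one, then
\[
|\mathrm{Cov}(F,F')|\le\frac14\sum_{i,i'}\mathrm{osc}_i(F)\,\big[(1-\mathsf D)^{-1}\big]_{ii'}\,\mathrm{osc}_{i'}(F'),
\]
where $\mathrm{osc}_i$ is the largest change caused by reversing $\zeta_i$.

Now $\Sigma_j=\E\Sigma'+\mathrm{Cov}(m)$, where $m=\bar t+\nabla\Phi(f+\JJ'\bar t)$ is the conditional mean of $t$. By \eqref{resp}, $\mathrm{osc}_i\ip hm\le Cn^{5/4}\alpha_i(h)$. By \eqref{dob}, $\|(1-\mathsf D)^{-1}\|\le2$ and
\[
\sum_i\alpha_i(h)^2\le2\sum_xh_x^2e^{-\dist(x,D_j)/\rho}.
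\]
This proves the bound on $q_j$.

Finally, let $\phi$ have Lipschitz constant $1/\rho_{j+1}=\rho^{-16}$, and let $\phi_i$ be its value at some point of $V_i$. Since $\diam V_i\le\rho^3$,
\[
\alpha_i(e^{\pm\phi}h)\le e^{1\pm\phi_i}\big\|he^{-\dist(\cdot,V_i)/2\rho}\big\|.
\]
The squares of the norms on the right sum to at most $2\|h\|^2$. By \eqref{dob}, the matrix $e^{\phi_i}\mathsf D_{ii'}e^{-\phi_{i'}}$ has row and column sums at most $1/2$. F\"ollmer's estimate thus gives $\|\mathrm{Cov}(m)\|_{\rho_{j+1}}\le Cn^{5/2}$. Hence $\|\Sigma_j\|_{\rho_{j+1}}\le n^{1/4}+Cn^{5/2}\le n^3$.
\end{proof}

\subsection{Contours and clumps}

For $f:\Lambda\to\{0,\pm1\}$, let $\partial f$ be the set of bonds at whose ends $f$ differs. Following a lattice path gives
\begin{equation}\label{shift}
\#\{x:f(x+z)\ne f(x)\}\le|z|\,|\partial f|.
\end{equation}
On $[-\pi,\pi]^d$ we have $|q|^{1+\delta}\le C\sum_{z\ne0}|z|^{-d-1-\delta}(1-\cos q\cdot z)$. So by \eqref{shift} the quadratic form of the multiplier $|q|^{1+\delta}$, evaluated at $f$, is at most $C|\partial f|$.

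Let $f,g$ be two such functions with disjoint supports. We may replace $J_k$ by $J_k-\hat J_k(0)$ in the pointwise product $f\cdot J_kg$, and (H3) gives
\begin{equation}\label{surf}
|\ip f{J_kg}|\le CR_k^{-\delta}(|\partial f|+|\partial g|),\qquad \|f\cdot J_kg\|^2\le CR_k^{-2\delta}|\partial g|.
\end{equation}
The same argument on $\Z^d$ bounds the $k$-th term of (P) by $CR_k^{-\delta}|\partial A|$. Hence $J^0=\sum_{R_k\le r}J_k$ satisfies (P) with constant $c_0/2$. It does so for every $A\subset\Lambda$ as well: lift $A$ to a periodic set and intersect it with large cubes. We denote by $J^1$ the rest of the interaction on the torus.

\smallskip
\emph{Contours.} Identify bonds with their midpoints. The \emph{components} of a set of bonds are its connected parts, when bonds at distance at most $2r$ are linked. A component $\gamma$ is \emph{small} if $\diam\gamma<L/4$. Deleting its bonds then leaves one connected set containing more than half the sites. This set is its \emph{exterior}, and the complement is its \emph{hull} $\hat\gamma$. We have $\partial\hat\gamma\subset\gamma$, so $|\hat\gamma|\le|\gamma|^2$ by the isoperimetric inequality.

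The \emph{contours} of $\s$ are the components of $\partial\s$. A small contour meets every plaquette in an even number of bonds. Hence it equals $\partial\omega_\gamma$ for a unique configuration $\omega_\gamma$ that is $+1$ outside $\hat\gamma$. For a union $\Gamma$ of small contours put $\omega_\Gamma=\prod_{\gamma\subset\Gamma}\omega_\gamma$. Let $\Omega^+$ be the set of $\s$ whose contours are all small and which satisfy $\s=\omega_{\partial\s}$.

For $\lambda\in[0,1]$, let $\mu$ be the Gibbs measure of $J^0+\lambda J^1$ conditioned on $\Omega^+$. It is translation invariant, and $\mu_L^+$ will be this measure at $\lambda=1$. For $A\subset\Lambda$ put
\[
Y_A(\s)=-2\beta\lambda\sum_{x\in A,\,y\notin A}J^1(x-y)\s_x\s_y.
\]

Suppose that $\s=\omega\tilde\s$, where $\Gamma=\partial\omega$ is a union of contours of $\s$, and let $A=\{\omega=-1\}$. A path of length at most $r$ meets at most one contour. So for $\dist(x,y)\le r$,
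\[
1-\s_x\s_y=(1-\omega_x\omega_y)+(1-\tilde\s_x\tilde\s_y).
\]
By the Peierls condition for $J^0$, the Boltzmann weights therefore satisfy
\begin{equation}\label{weights}
\mathrm{weight}(\s)\le e^{-c_0\beta|\Gamma|+Y_A(\tilde\s)}\,\mathrm{weight}(\tilde\s).
\end{equation}

Until subsection 3.6 we fix $\lambda$ and \emph{assume} that
\begin{equation}
\mu\big(e^{2Y_A}\big)\le e^{|\partial A|}\qquad\text{for all }A\subset\Lambda.\tag{B}
\end{equation}
Our aim is to halve the exponent. By \eqref{weights}, (B) and the Cauchy--Schwarz inequality, every $F\ge0$ satisfies
\begin{equation}\label{erase}
\mu\Big(\one_{\{\Gamma\text{ is a union of contours of }\s\}}\,F(\omega_\Gamma\s)\Big)\le e^{-\tau|\Gamma|}\,\mu(F^2)^{1/2}.
\end{equation}

\smallskip
\emph{Clumps.} For a finite set $S$ of sites and bonds, let $\ell(S)$ be the least cost of a closed sequence of points that visits all of $S$. A step of length $z$ costs $\log(2+z)$. Skipping a point does not increase the cost, so $\ell$ is monotone. Moreover
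\begin{equation}\label{tour}
\ell(S\cup S')\le\ell(S)+\ell(S')+2\log(2+\dist(S,S')),\qquad \ell(\gamma)\le2|\gamma|\log(2+2r)
\end{equation}
for any component $\gamma$.

A nonempty set $S$ of bonds is a \emph{clump at $x$} if $\ell(S\cup\{x\})\le\kappa|S|$. Listing a clump with $n$ bonds along an optimal tour from $z_0=x$ gives
\[
1\le e^{(d+1)\kappa n}\prod_{i=1}^n(2+\dist(z_{i-1},z_i))^{-d-1}.
\]
Summing over the $z_i$, there are at most $e^{C\kappa n}$ such clumps. Hence, for real $n\ge1$,
\begin{equation}\label{count}
\sum_{S\text{ clump at }x,\ |S|\ge n}|S|^2e^{-(\tau-1)|S|}\le e^{-\tau n/2}.
\end{equation}

Let $N_x(\s)$ be the largest size of a union of contours of $\s$ that is a clump at $x$, or zero if there is none. By \eqref{tour}, a contour is a clump at every point of its hull. So \eqref{erase} and \eqref{count} give
\begin{equation}\label{tail}
\mu(N_x\ge n)\le e^{-\tau n/2},\qquad \mu(\s_x=-1)\le e^{-\tau/2}.
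\end{equation}
A component $\gamma$ that is not small has at least $L/8r$ bonds. For large $L$ it therefore satisfies
\begin{equation}\label{large}
|\gamma|\ge2\sqrt L,\qquad \ell(\gamma\cup\{x\})\le\kappa|\gamma|/4\quad\text{for every }x.
\end{equation}

\subsection{Two copies}

Let $\E$ now denote expectation over two independent samples $\s,\s'$ of $\mu$. Put
\[
s=\frac{\s+\s'}2,\qquad t=\frac{\s-\s'}2,\qquad M_x=n_0+2N_x(\s)+2N_x(\s').
\]

\begin{lemma}\label{two}
The set $\Omega^+\times\Omega^+$ can be partitioned into classes, each carrying weights $(W_x)$, with the following properties.
\begin{enumerate}
\item[\rm(a)] On each class $s$ is constant, and the conditional law of $t$ is symmetric and satisfies \eqref{subg}.
\item[\rm(b)] Every pair in the class satisfies $W_x\le M_x^\nu$ for all $x$.
\item[\rm(c)] Either $M_x\ge\sqrt L$ for all $x$ and all pairs in the class, or the conditional law of $t$ is the law $\pi_0$ of subsection 3.1, with $\JJ_k=2\beta\lambda J_k$ and weights \eqref{W}. In the second case, the polymer containing $x$, if there is one, has diameter at most $M_x^{48a}$.
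\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=\partial\s\cup\partial\s'$. We first note that, for $S\subset B$,
\begin{equation}\label{half}
\ell(S\cup\{x\})\le\kappa|S|/4\quad\Longrightarrow\quad|S|\le2N_x(\s)+2N_x(\s').
\end{equation}
Indeed, one of the two copies contains at least half of $S$. Completing this part to whole contours of that copy gives a clump at $x$, by \eqref{tour}.

If $B$ has a component that is not small, take the class $\{(\s,\s'),(\s',\s)\}$ and $W_x=L^d$. Then (a) is immediate, while (b) and (c) follow from \eqref{large} and \eqref{half}.

Suppose now that all components of $B$ are small. The hulls of two components $\gamma\ne\gamma'$ are nested or disjoint. To see this, observe that the ends of the bonds of $\gamma'$ can be joined without crossing $\gamma$, so they are all inside $\hat\gamma$ or all outside it. If they are inside, the exterior of $\gamma$ is contained in that of $\gamma'$. If neither component is inside the other, no bond leaves $\hat\gamma\cap\hat\gamma'$, and this set is empty.

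\smallskip
\emph{Groups.} Start with the components whose hulls are maximal, each forming a group of bonds. The level of a group $G$ is the least $j$ with $|G|\le n_j$. As long as two groups are at distance at most $\rho_j^2$, where $j$ is the smaller of their levels, merge them, using a fixed rule to choose the pair. For a final group $G$, let $V_G$ be the union of its hulls.

A group of level $j$ is connected by steps of length at most $\rho_j^2$, and $|V_G|\le|G|^2$. A path between disjoint hulls crosses both of their components, so $\dist(V_G,V_{G'})\ge\dist(G,G')$. Hence the sets $V_G$ satisfy \eqref{sparse}, and any two of them are more than $r$ apart.

By \eqref{tour}, a merger in which the smaller group has $m$ bonds adds at most $C(1+\log m)\log r$ to the cost. Charge this equally to those $m$ bonds. Each time a bond is charged, the size of its group at least doubles. The total charge per bond is thus at most $C\log r$, and
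\begin{equation}\label{cost}
\ell(G)\le C|G|\log r.
\end{equation}

\smallskip
\emph{Classes.} Both copies equal $+1$ outside the sets $V_G$. Exchanging them on one $V_G$ exchanges their contours in whole components of $B$. This preserves $\Omega^+\times\Omega^+$, $B$ and $s$, and reverses $t$ on $V_G$. We take as classes the orbits of these exchanges, and put $v_G=t\one_{V_G}$ for one pair in the orbit.

With $J'=J^0+\lambda J^1$, the weight of a pair is $e^{\beta\ip s{J's}+\beta\ip t{J't}}$. The term $\ip t{J^0t}$ is constant on a class, because $J^0$ has range $r$. So $t$ has the law $\pi_0$, with $\|\JJ_k\|\le2\beta C_0R_k^{-\delta}\le R_k^{-\delta/2}$. Proposition \ref{poly} gives (a).

Suppose that $j\ge1$ and $\dist(x,D_j)\le\rho_j^2$. Then some group $G$ with $|G|>n_{j-1}$ lies within distance $2\rho_j^2$ of $x$, and $\log(2+2\rho_j^2)\le C\log|G|$. By \eqref{tour}, \eqref{cost} and \eqref{half}, we get $n_{j-1}\le M_x$, that is, $n_j\le M_x^{16}$. This proves the diameter bound in (c), the case of level zero being trivial. The other levels $j\ge1$ contribute at most $\sum_jn_j^3e^{-\rho_j}\le1$ to \eqref{W}. Hence $W_x\le n_0^3+2M_x^{48}+1\le M_x^\nu$.
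\end{proof}

\subsection{The two-point function}

Let $u(x-y)=\mathrm{Cov}_\mu(\s_x,\s_y)=2\E\,t_xt_y$. We also regard $u$ as a matrix.

\begin{lemma}\label{cov}
Under {\rm(B)}, $\|u\|\le\beta^C$, and $\sum_{|x|\le R}|x|u(x)^2\le(\log R)^C$ for $R\ge3$.
\end{lemma}

\begin{proof}
By lemma \ref{two} and \eqref{tail},
\[
\ip h{uh}\le2\sum_xh_x^2\,\E M_x^\nu\le\beta^C\|h\|^2.
\]
Also $|u(x)|\le4e^{-\tau/2}$, so the sites with $|x|\le4e^{\sqrt\beta}$ contribute at most one to the sum in the statement. It remains to show that
\begin{equation}\label{shell}
\sum_{2R\le|x|\le4R}u(x)^2\le\frac{(\log R)^C}R\qquad\text{for }e^{\sqrt\beta}\le R\le dL/4.
\end{equation}
In this proof, $\pl$ stands for any quantity bounded by $(\log R)^C$. This includes $\beta$, $r$ and $\|u\|$.

Let $Q$ be a cube of side $\lfloor R/d\rfloor$, and set
\[
Q'=\{y:R\le\dist(y,Q)\le4R\},\qquad \mathsf P=\one_Q\,u\,\one_{Q'}.
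\]
Then $\|\mathsf P\|\le\pl$ and $\E\ip t{\mathsf Pt}=\frac12\|\mathsf P\|_\HS^2$. Moreover $\|\mathsf P\|_\HS^2$ is at least $|Q|$ times the left side of \eqref{shell}. So it suffices to prove $\|\mathsf P\|_\HS^2\le\pl\,R^{d-1}$.

Call a class regular if it contains a pair with $N_y(\s),N_y(\s')\le\log(R+\dist(y,Q))$ for all $y$. By \eqref{tail}, the other classes have total probability at most $R^{-4d}$. They contribute at most one to $\E\ip t{\mathsf Pt}$.

Fix a regular class. The second alternative of lemma \ref{two}(c) holds, and
\[
W_y\le\big(\log(R+\dist(y,Q))\big)^C.
\]
Write $t=t_I+t_O$, where $t_I$ comes from the polymers meeting $Q$. Then $t_O$ vanishes on $Q$, and $t_I$ is supported in the set $Q^+$ of sites within distance $\pl$ of $Q$. In particular $\ip t{\mathsf Pt}=\ip{t_I}{\mathsf Pt_O}$. Let $\pi^*$ be the product of the zero field laws of the two subfamilies. Then
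\[
\pi_0\propto e^Y\pi^*,\qquad Y=\sum_k\ip{t_I}{K_kt_O},\qquad K_k=\one_{Q^+}\JJ_k\one_{Q^c}.
\]

For a matrix $K$ put $\tilde K=W^{1/2}KW^{1/2}$. Apply \eqref{subg} to $t_I$, linearize the resulting square with a standard Gaussian vector, and apply \eqref{subg} to $t_O$. This gives
\begin{equation}\label{bilin}
\pi^*\big(e^{\ip{t_I}{Kt_O}}\big)\le\det(1-\tilde K\tilde K^T)^{-1/2}\le e^{\|\tilde K\|_\HS^2}\qquad\text{if }\|\tilde K\|\le\tfrac12.
\end{equation}

For each $z$, at most $R^{d-1}(\pl+C|z|)$ sites $x\in Q^+$ have $x+z\notin Q$. Hence, by (H1) and (H2),
\[
\|\tilde K_k\|\le(k+\log R)^CR_k^{-\delta/2},\qquad \|\tilde K_k\|_\HS\le(k+\log R)^CR^{(d-1)/2}R_k^{-\delta}.
\]
Choose $k_1$ with $R_{k_1}\le\pl$ and $\sum_{k>k_1}\|\tilde K_k\|\le1/4$. The terms of $Y$ with $k\le k_1$, estimated entry by entry, are bounded in total by $\pl\,R^{d-1}$.

Let $w\le\pl$ be a number, at least one and independent of the class, that bounds $W$ on $Q\cup Q'$. Put $\epsilon=[8w^2(1+\|u\|)]^{-1}$. By symmetry $\pi^*(Y)=0$, so $\pi^*(e^Y)\ge1$. Jensen's inequality and \eqref{bilin} now give
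\[
\epsilon\,\pi_0\big(\ip t{\mathsf Pt}\big)\le\log\pi^*\big(e^{\epsilon\ip{t_I}{\mathsf Pt_O}+Y}\big)\le\pl\,R^{d-1}+2\epsilon^2w^2\|\mathsf P\|_\HS^2.
\]
Dividing by $\epsilon$ and averaging over the classes, we get
\[
\tfrac12\|\mathsf P\|_\HS^2\le\pl\,R^{d-1}+\tfrac14\|\mathsf P\|_\HS^2,
\]
as required.
\end{proof}

\subsection{The energy across a cut}

\begin{proposition}\label{improve}
If {\rm(B)} holds, then $\mu(e^{2Y_A})\le e^{|\partial A|/2}$ for all $A\subset\Lambda$.
\end{proposition}

\begin{proof}
Let $Y_{A,k}$ be the contribution of $J_k$ to $Y_A$. Since $\sum_{R_k>r}R_k^{-\delta/20}\le1$, H\"older's inequality reduces the claim to
\begin{equation}\label{goal}
\mu\big(e^{\ip\s{K\s}}\big)\le e^{|\partial A|/2},\qquad \ip\s{K\s}=2R_k^{\delta/20}\,Y_{A,k}(\s),
\end{equation}
for each $k$ with $R:=R_k>r$. Here
\[
K=-2\beta\lambda R^{\delta/20}\,(\one_AJ_k\one_{A^c}+\one_{A^c}J_k\one_A),\qquad 4\beta R^{\delta/20}\le R^{\delta/10}.
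\]
The matrix $K$ is supported on $U\times U$, where $U$ is the set of sites within distance $R$ of $\partial A$. Put
\[
n=R^{1/a},\qquad w=R^{\delta/20},\qquad \psi=|U|e^{-\tau n/2},\qquad \GG=\{\s:N_x(\s)<n\text{ for all }x\in U\}.
\]
Since $|U|\le CR^d|\partial A|$, we have
\begin{equation}\label{psi}
\psi\le\sqrt{|U|\psi}\le|\partial A|/R.
\end{equation}

\smallskip
\emph{Step 1: erasing the large clumps.}
As long as $\s\notin\GG$, erase a union of contours that has at least $n$ bonds and is a clump at some point of $U$, choosing it by a fixed rule. This ends at a configuration $T\s=\omega_\Gamma\s\in\GG$, where $\Gamma$ is a disjoint union of such clumps. By \eqref{count}, the possible sets $\Gamma$ satisfy
\begin{equation}\label{sumG}
\sum_\Gamma e^{-(\tau-1)|\Gamma|}\le e^\psi.
\end{equation}
Erasing a clump $S$ changes at most $|S|^2$ spins. So \eqref{erase} and \eqref{count} give
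\begin{equation}\label{close}
\mu\big(\|T\s-\s\|^2\big)\le4\psi.
\end{equation}

We use \eqref{erase} in two further ways. First,
\begin{equation}\label{up}
\mu\big(e^{\ip\s{K\s}}\big)\le\sum_\Gamma e^{-\tau|\Gamma|}\,\mu\big(\one_\GG e^{\ip\s{K_\Gamma\s}}\big)^{1/2},\qquad K_\Gamma=2\omega_\Gamma K\omega_\Gamma.
\end{equation}
Second, any real function $F$ satisfies $\mu(e^{F\circ T/2})\le e^\psi\mu(\one_\GG e^F)^{1/2}$. By Jensen's inequality,
\begin{equation}\label{low}
\mu(\one_\GG e^F)\ge e^{-2\psi+\mu(F\circ T)}.
\end{equation}

\smallskip
\emph{Step 2: concentration on $\GG$.}
On $\GG\times\GG$, lemma \ref{two} gives $W_x\le(5n)^\nu\le w$ for $x\in U$. Let $h$ be supported in $U$ and constant on each class. Summing \eqref{subg} over the classes that meet $\GG\times\GG$, we get
\begin{equation}\label{pair}
\E\Big[\one_{\GG\times\GG}\,e^{\ip ht-\frac w2\|h\|^2}\Big]\le1.
\end{equation}
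For deterministic $h$ this implies
\[
\mu(\one_\GG e^{\ip h\s})\,\mu(\one_\GG e^{-\ip h\s})\le e^{2w\|h\|^2}.
\]
With $\bar\s=\mu(T\s)$, it follows from \eqref{low} that
\begin{equation}\label{lin}
\mu\big(\one_\GG e^{\ip h\s}\big)\le e^{2\psi+\ip h{\bar\s}+2w\|h\|^2}.
\end{equation}

Now let $X(\s)=\ip\s{K_\Gamma\s}$, so that $X(\s)-X(\s')=4\ip{K_\Gamma s}t$. Use the Cauchy--Schwarz inequality and \eqref{pair} with $h=8K_\Gamma s$:
\[
\mu(\one_\GG e^X)\,\mu(\one_\GG e^{-X})\le\E\big[\one_{\GG\times\GG}\,e^{32w\|K_\Gamma s\|^2}\big]^{1/2}\le\mu\big(\one_\GG e^{16w\|K_\Gamma\s\|^2}\big).
\]
The last exponential is the average of $e^{\ip h\s}$ over $h=\sqrt{32w}\,K_\Gamma g$, where $g$ is a standard Gaussian vector. By (H1), $\|K_\Gamma\|\le CR^{-9\delta/10}$, so $128w^2\|K_\Gamma\|^2\le1/2$. Apply \eqref{lin}, integrate over $g$, and use \eqref{low} with $F=-X$. The result is
\begin{equation}\label{HW}
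\log\mu(\one_\GG e^X)\le4\psi+\mu(X\circ T)+128w^2\|K_\Gamma\|_\HS^2+32w\|K_\Gamma\bar\s\|^2.
\end{equation}

\smallskip
\emph{Step 3: every term is of surface order.}
Put $b=|\partial A|+|\Gamma|$. By \eqref{shift} and (H2),
\[
\|K_\Gamma\|_\HS^2\le CR^{-9\delta/5}|\partial A|.
\]
Apply \eqref{surf} to $\omega_\Gamma\one_A$ and $\omega_\Gamma\one_{A^c}$. For the constant vector $\one$, this gives
\[
|\ip\one{K_\Gamma\one}|\le CR^{-9\delta/10}\,b,\qquad \|K_\Gamma\one\|^2\le CR^{-9\delta/5}\,b.
\]
By translation invariance, $\mu(\s)=m\one$ with $|m|\le1$. Using \eqref{shift}, (H2) and lemma \ref{cov},
\[
|\mu(X)-m^2\ip\one{K_\Gamma\one}|\le2R^{\delta/10}|\partial A|\sum_z|z|\,|J_k(z)u(z)|\le CR^{-9\delta/10}(\log R)^C|\partial A|.
\]
Finally, \eqref{close} gives
\[
|\mu(X\circ T)-\mu(X)|\le4\|K_\Gamma\|\sqrt{|U|\psi},\qquad \|K_\Gamma\bar\s\|\le\|K_\Gamma\one\|+2\|K_\Gamma\|\sqrt\psi.
\]

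Together with \eqref{psi}, these estimates bound the right side of \eqref{HW} by $CR^{-\delta/2}b\le b/2$. By \eqref{up} and \eqref{sumG},
\[
\mu\big(e^{\ip\s{K\s}}\big)\le e^{|\partial A|/4+\psi}\le e^{|\partial A|/2},
\]
which is \eqref{goal}.
\end{proof}

\subsection{End of the proof of theorem 1}

For fixed $\beta$ and $L$, condition (B) consists of finitely many inequalities that depend continuously on $\lambda$. Those with $\partial A=\emptyset$ are identities. The set of $\lambda\in[0,1]$ for which (B) holds is closed and contains $0$. By proposition \ref{improve} it is also open. So (B) holds at $\lambda=1$, and (ii) and (iii) follow from \eqref{tail} and lemma \ref{cov}.

For an arbitrary $\s$, let $\Gamma$ be the union of its contours that are not small. Erasing the small contours shows that $\Gamma=\partial A$ for some $A$. Thus $\s=\pm(1-2\one_A)\tilde\s$ with $\tilde\s\in\Omega^+$. By \eqref{weights} and (B), the configurations with a given $\Gamma$ have total weight at most $2e^{-\tau|\Gamma|}$ times that of $\Omega^+$. By \eqref{large} and \eqref{count},
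\[
\sum_{\Gamma\neq\emptyset}e^{-\tau|\Gamma|}\le\exp\big(e^{-\tau\sqrt L}\big)-1\longrightarrow0.
\]
The configurations with $\Gamma=\emptyset$ form the disjoint union of $\Omega^+$ and $-\Omega^+$. This proves (i).

The bound on $\mu_L(\s_x\s_y)$ follows from (i) and (ii). The bound on the pressure follows by restricting the partition function to $\pm\Omega^+$ and using Jensen's inequality.

Finally, $\mu_L\big(F\,(\s_x-\tanh\beta h_x)\big)=0$ whenever $F$ does not depend on $\s_x$, where $h_x$ is the local field on the torus. Take for $F$ a local function times the indicator of $\sum_{y\ne x}\s_y>0$. By (ii), (iii) and Chebyshev's inequality, this event has probability tending to one under $\mu_L^+$ and to zero under $\mu_L^-$. So by (i) the identity holds under $\mu_L^+$, for local $F$, up to an error that vanishes as $L\to\infty$. By (H1) and translation invariance, the tail of the series defining $h_x$ is small in $L^2(\mu_L^+)$, uniformly in $L$. Hence every weak limit point is a Gibbs state. \hfill$\square$

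\section{Examples. Oscillating power laws and the RKKY model}

Fix a smooth radial function $\eta$ on $\mathbb R^d$ that equals one near the origin and is supported in $\{|x|<1\}$. We decompose a long range term by multiplying it by $\eta(x/R_k)-\eta(x/R_{k-1})$, for $k\ge1$. A nearest neighbour term is placed in $J_0$.

Let $\chi$ be smooth and radial, with compact support away from the origin, and let $R\ge1$. The Fourier transform on $\mathbb R^d$ of
\[
f_R(x)=\cos(k_*\|x\|+\varphi)\,\|x\|^{-p}\chi(x/R)
\]
satisfies, for every $N$,
\begin{equation}\label{BR}
|\hat f_R(\xi)|\le C_NR^{(d+1)/2-p}\Big(1+R\,\big|\|\xi\|-k_*\big|\Big)^{-N}.
\end{equation}
Here the constants may depend on $k_*,p,\chi$. For $\|\xi\|\ge k_*/2$, this follows from the asymptotics of the Fourier transform of the sphere \cite[Ch.~VIII]{St} and integration by parts in the radius. At a fixed positive distance from the sphere $\|\xi\|=k_*$, the phases $\pm k_*\|x\|+\xi\cdot x$ have no critical point. There $\hat f_R$ and its derivatives are $O\big((R+R\|\xi\|)^{-N}\big)$. By Poisson summation, the lattice Fourier transform of $f_R$ is $\sum_{g\in2\pi\Z^d}\hat f_R(q+g)$.

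\begin{proof}[Proof of corollary \ref{osc}]
Consider the oscillating term without the factor $\varepsilon$, and first let $p>(d+1)/2$. Choose $\delta\in(0,1)$ with $\delta\le p-(d+1)/2$. Then \eqref{BR} gives (H1), and $\sum_xJ_k(x)^2\le CR_k^{d-2p}$ gives (H2).

By the assumption on $k_*$, the points $q+g$ stay away from the sphere when $q$ is small. So the second derivatives of $\hat J_k$ are $O(R_k^{-N})$ near zero. Since $\hat J_k$ is even, and (H1) covers the other values of $q$,
\[
|\hat J_k(q)-\hat J_k(0)|\le CR_k^{-\delta}|q|^2.
\]
This gives (H3). Summing over $k$ and adding the nearest neighbour term gives \eqref{LT} for small $|\varepsilon|$.

Now let $p<(d+1)/2$, and let $J^{(L)}$ be the oscillating term on the torus. Its cutoff $\eta(x/R)$ has $R$ comparable to $L$. Take
\[
\phi(x)=\cos(k_*\|x\|+\varphi)\,\chi(x/R),
\]
where $\chi\ge0$ is nonzero and supported where $\eta=1$. Write $2\cos^2z=1+\cos2z$ and use \eqref{BR} with $2k_*$ in place of $k_*$. For large $L$ this gives $\sum_xJ^{(L)}(x)\phi(x)\ge cL^{d-p}$. On the other hand, \eqref{BR} with $p=0$ gives $L^{-d}\sum_q|\hat\phi(q)|\le CL^{(d-1)/2}$, where $q$ runs over the momenta of the torus. By Parseval's identity, some such $q$ satisfies
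\[
|\hat J^{(L)}(q)|\ge cL^{(d+1)/2-p}.
\]
For independent spins with means $\cos q\cdot x$, the expectation of $\ip\s{J^{(L)}\s}$ is $\frac12\hat J^{(L)}(q)L^d$ or $\hat J^{(L)}(q)L^d$. So for one sign of $\varepsilon$, the minimal energy per site tends to $-\infty$ along a subsequence.
\end{proof}

\begin{proof}[Proof of corollary \ref{rkky}]
Put $k_*=2k_F<1$. The interaction is a linear combination of two terms of the previous kind, with $p=3$ and $p=4$. So (H1)--(H3) hold, and we only have to check \eqref{LT}.

The Fourier transform of $F(\|x\|)$ on $\mathbb R^3$ is $2\pi\mathfrak l(\|\xi\|)$, where $\mathfrak l$ is the Lindhard function \cite{RK},
\[
\mathfrak l(z)=1+\frac{1-z^2}{2z}\log\Big|\frac{1+z}{1-z}\Big|.
\]
It equals $2-\sum_{n\ge1}2z^{2n}/(4n^2-1)$ for $z\le1$, and it is at most one for $z\ge1$. Hence
\[
\mathfrak l(0)-\mathfrak l(z)\ge\tfrac23\min(z^2,1).
\]

Apply Poisson summation to the dyadic pieces of $(1-\eta(x))F(k_*\|x\|)$, which agrees with $J$ on $\Z^3$. For $q\in[-\pi,\pi]^3$ we obtain
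\[
\hat J(q)=2\pi k_*^{-3}\,\mathfrak l(\|q\|/k_*)+E(q).
\]
The even function $E$ consists of the terms with $g\ne0$, minus the transform of $\eta(x)F(k_*\|x\|)$.

Since $|F(z)|\le C/z$, this last transform has second derivatives $O(k_*^{-1})$. For $g\ne0$ we have $\|q+g\|\ge\pi>2k_*$. Integration by parts then bounds the second derivatives of the piece of radius $R$ by
\[
C_Nk_*^{-1}R^4(R\|q+g\|)^{-N},
\]
uniformly in $k_*$. For $R\le1/k_*$ one uses that $zF(z)$ is smooth, and for $R>1/k_*$ one includes the oscillation in the phase. Summing over $R$ and $g$ gives $|E(q)-E(0)|\le Ck_*^{-1}|q|^2$. Therefore
\[
\hat J(0)-\hat J(q)\ge\big(ck_*^{-3}-Ck_*^{-1}\big)|q|^2,
\]
with $c,C$ independent of $k_*$. This is \eqref{LT} when $k_F$ is small.
\end{proof}

\end{document}
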